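\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\title{Prescribing scalar curvatures:\\ a converse to the Kazdan--Warner identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kazdan--Warner identity obstructs the scalar curvature equation on the round sphere. It sees neither the sign of the solution nor a constant added to the prescribed function. We show that in all sufficiently high dimensions, and up to these two features, it is the only obstruction: a smooth function $k$ satisfies the Kazdan--Warner condition if and only if the equation for $k+c$ has a nontrivial, possibly sign changing solution for some constant $c$. No non degeneracy, symmetry or index condition is required. Moreover every probability measure compatible with the identity is a limit of normalised volume measures of solutions. In particular every probability measure on the sphere is such a limit for the Yamabe equation. The solutions consist of one positive bubble and many negative ones along a geodesic net.
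\end{abstract}

\begin{center}
{\it Key Words: } Conformal geometry, scalar curvature, Kazdan--Warner identity, nodal solutions, geodesic nets
\end{center}

\tableofcontents

\section{Introduction}

Deciding which functions on the round sphere are conformal scalar curvatures leads to an elliptic equation with critical Sobolev exponent. What is known about this equation falls into two groups, obstructions and existence criteria, with a wide gap between them.

The basic obstruction is due to Kazdan and Warner \cite{KW} and, in its general form, to Bourguignon and Ezin \cite{BE}. A curvature function cannot be monotone along a conformal flow, unless it is invariant under that flow. For a long time it was open whether this condition is also sufficient. For positive solutions it is not, see \cite{CL},\cite{HL}, not even among functions arbitrarily close to a constant, see \cite{MM},\cite{GLM}.

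The existence criteria, for instance \cite{BC},\cite{CY},\cite{Li},\cite{MM}, come from an analysis of the loss of compactness and are phrased in terms of the critical points of the prescribed function. A theorem of Mayer \cite{M}, which is our starting point, shows why. For a non degenerate positive Morse function in dimension $n\geq 5$, the critical points at infinity of zero weak limit are sums of simple peaks at distinct critical points with negative Laplacian. The Kazdan--Warner condition, in contrast, involves the gradient everywhere. A function with only two critical points may or may not satisfy it.

The Kazdan--Warner identity also holds for solutions which change sign, and in this larger class we prove a converse. Once both signs are allowed, bubbles need not sit at critical points, because they can hold each other in place. We build rigid frames of bubbles, whose mass is distributed as we please. Such a frame can only move by the conformal group, and the condition for it to be at rest is precisely the Kazdan--Warner identity.

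\subsection{Setting}

Let $(S^n,g_0)$ be the unit sphere in $\R^{n+1}$ and put
\[
s=n-2,\quad p=\frac{n+2}{n-2},\quad 2^*=\frac{2n}{n-2},\quad f(u)=|u|^{p-1}u,\quad L=1-\frac{4}{n(n-2)}\Delta .
\]
For $K\in C^\infty(S^n)$ we consider
\begin{equation}\label{eq}
Lu=Kf(u),\qquad u\not\equiv 0 .
\end{equation}
Solutions in $W^{1,2}(S^n)$ are of class $C^2$ and, by unique continuation, vanish on no open set. The generalised conformal metric $|u|^{4/(n-2)}g_0$, cf.\ \cite{AH}, has scalar curvature $n(n-1)K$ wherever $u\neq0$. Its normalised volume measure is
\[
\mu_u=\Big(\int|u|^{2^*}\Big)^{-1}|u|^{2^*}dx .
\]
We use the scalar product $\langle u,w\rangle=\int wLu$ with norm $\|\cdot\|$, so that solutions are critical points of
\[
J_K(u)=\frac12\|u\|^2-\frac1{2^*}\int K|u|^{2^*}.
\]
The conformal group $G$, with Lie algebra $\mathfrak g$, acts isometrically by $g_*u=|\det dg^{-1}|^{1/2^*}u\circ g^{-1}$, and $J_K(g_*u)=J_{K\circ g}(u)$. For any smooth vector field $X$, testing \eqref{eq} gives
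\begin{equation}\label{poh}
-\frac1{2^*}\int (XK)|u|^{2^*}=B_X(u):=\Big\langle u,\,Xu+\frac{\operatorname{div}X}{2^*}u\Big\rangle ,
\end{equation}
and $B_X=0$ for $X\in\mathfrak g$. Hence solutions satisfy the Kazdan--Warner identity
\begin{equation}\label{kwid}
\int XK\,d\mu_u=0\quad\text{for all }X\in\mathfrak g .
\end{equation}

\subsection{Necessity and sufficiency}

\begin{definition}
We say that $k\in C^\infty(S^n)$ satisfies the Kazdan--Warner condition, if
\begin{equation}\label{kw}
X\in\mathfrak g\ \text{ and }\ Xk\geq0\quad\Longrightarrow\quad Xk\equiv0 .
\end{equation}
\end{definition}

This condition does not distinguish $k$ from $k+c$. Modulo constants it characterises solvability.

\begin{thm}\label{t1}
There exists $n_0$ such that for all $n\geq n_0$ and $k\in C^\infty(S^n)$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $k$ satisfies the Kazdan--Warner condition.
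\item For some $c\in\R$ equation \eqref{eq} with $K=k+c$ has a solution.
\item For all large $c$ equation \eqref{eq} with $K=k+c$ has sign changing solutions, and the number of conformally inequivalent ones tends to infinity with $c$.
\end{enumerate}
\end{thm}

The identity is also the only constraint on the limiting distribution of the volume.

\begin{thm}\label{t2}
Let $n\geq n_0$, let $k$ satisfy \eqref{kw} and let $\mu$ be a probability measure on $S^n$. There are solutions $u_c$ of \eqref{eq} with $K=k+c$ and $\mu_{u_c}\rightharpoonup\mu$ as $c\to\infty$, if and only if
\begin{equation}\label{bal}
\int Xk\,d\mu=0\quad\text{for all }X\in\mathfrak g .
\end{equation}
In particular every probability measure on $S^n$ is a weak limit of measures $\mu_u$ with $Lu=|u|^{\frac4{n-2}}u$.
\end{thm}

The additive constant cannot be omitted.

\begin{thm}\label{t3}
For every $n\geq5$ there is a positive $K\in C^\infty(S^n)$ satisfying \eqref{kw}, for which \eqref{eq} has no solution of any sign.
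\end{thm}

Two limitations should be kept in mind. Our solutions change sign, and we make no claim about positive ones. Also $n_0$ is an absolute constant which we do not compute, and Theorems \ref{t1} and \ref{t2} remain open below it. The restriction to the sphere, on the other hand, is no loss. On every other closed connected manifold of positive Yamabe type, $k+c$ is a conformal scalar curvature for large $c$ by \cite{Au},\cite{Sc}.

Sign changing solutions for constant $K$ were first found by Ding \cite{D}. Del Pino, Musso, Pacard and Pistoia \cite{dP1},\cite{dP2} introduced the ansatz of a positive bubble and negative bubbles along circles, which was developed in \cite{MW},\cite{MMW},\cite{MeM},\cite{LS}. These constructions rely on symmetry groups. We keep the ansatz and its scaling, but let the strings of bubbles branch. Gluing along balanced weighted graphs goes back to Kapouleas \cite{K}. Ao, Musso, Pacard and Wei \cite{AMPW} used it for exponentially decaying spikes in the plane, and the requirement that angles exceed $60^\circ$ appears there as well. The reduction in Section \ref{s3} follows the usual scheme, cf.\ \cite{B}, and the final perturbation of a conformal orbit follows \cite{CY},\cite{AGP}, where the orbit is that of a single bubble.

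To prove Theorems \ref{t1} and \ref{t2} we will
\begin{enumerate}[label=(\roman*)]
\item approximate any probability measure by the mass of a non degenerate weighted geodesic net;
\item reduce \eqref{eq} to an interaction energy of point charges, uniformly in the number of bubbles;
\item show by a priori estimates and a homotopy that this energy has non zero degree near the net;
\item balance the resulting solutions against $k$, using the conformal invariance of $\int|\nabla k|^n$.
\end{enumerate}
From now on $n\geq11$, except in the proof of Theorem \ref{t3}.

\section{Geodesic nets}\label{s2}

A \emph{net} $\Gamma$ is a finite graph embedded in $S^n$ without isolated vertices, whose edges $e$ are geodesic arcs of length $\ell_e\in(0,\pi)$ and carry \emph{tensions} $T_e>0$ with
\[
\sum_{e\ni v}T_e\nu_{e,v}=0\quad\text{at every vertex }v .
\]
Here $\nu_{e,v}$ is the unit tangent at $v$ pointing into $e$. Let $y^0=(y^0_v)$ be the positions of the vertices, and for $y$ near $y^0$ let $\ell_e(y)$ be the distance between the end points of $e$. Then $y^0$ is a critical point of
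\[
\mathcal E(y)=\frac1s\sum_eT_e\,\ell_e^{1-s}\,\ell_e(y)^s .
\]

\begin{definition}
A net is \emph{non degenerate}, if its vertices span $\R^{n+1}$ and the kernel of $\nabla^2\mathcal E(y^0)$ consists of infinitesimal rotations only. It is \emph{admissible}, if in addition at each vertex at most four edges meet, their mutual angles are at least $65^\circ$, and the ratios of their tensions are at most $2$. We put
\[
\theta_e=T_e^{\frac1{s-1}}
\]
and denote by $\mu_\Gamma$ the probability measure proportional to $\sum_e\theta_e^{-1}\mathcal H^1\lfloor e$.
\end{definition}

Note that edges of small tension are heavy. The aim of this section is

\begin{proposition}\label{dense}
The measures $\mu_\Gamma$ of admissible nets are weakly dense among probability measures on $S^n$.
\end{proposition}

Consider continuous fields $Y:\Gamma\to\R^{n+1}$, tangent to $S^n$ and of class $W^{1,2}$ on the edges. Write $Y^\top$ for the scalar component along an edge and $Y^\perp$ for the normal part. The second variation of $\sum_e\frac{T_e}s\int|\gamma_e'|^s$ is
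\[
Q(Y)=\sum_eT_e\int_e(s-1)|(Y^\top)'|^2+|(Y^\perp)'|^2-|Y^\perp|^2 .
\]
As $\ell_e<\pi$, this form is positive definite on fields vanishing at the vertices. Minimising it with given vertex values yields $\nabla^2\mathcal E(y^0)$, so the kernels of the two forms correspond.

It suffices to approximate $\sum_{\alpha=1}^Nw_\alpha\delta_{x_\alpha}$, where $w_\alpha>0$, $N\geq3(n+1)$ and any $n+1$ of the $x_\alpha$ are linearly independent. Choose three dimensional subspaces $V_\alpha\ni x_\alpha$, any four of which are independent. In each $V_\alpha\cap S^n$ take four great circles through $\pm x_\alpha$ at consecutive angles of $45^\circ$. We call them the $\alpha$-circles.

For an $\alpha$-circle $C$ and an $\alpha'$-circle $C'$ with $\alpha<\alpha'$, choose four pairs $(b,b')\in C\times C'$ close to a maximiser of $b\cdot b'$ and with linearly independent tensors $b\otimes b'$. The great circle through $b$ and $b'$ is called a \emph{connector}. It crosses $C$ and $C'$ almost orthogonally at its \emph{feet} $\pm b,\pm b'$. We choose all feet different from each other and from the $\pm x_\alpha$. By the independence of the $V_\alpha$, the connectors are then pairwise disjoint and meet $\bigcup V_\alpha$ only at their feet. Let $\Gamma_0$ be the union of all these circles, with tension $1$ on the connectors and $T$ on the $\alpha$-circles.

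\begin{lemma}\label{frame}
For some $T\in[1,2]$ the net $\Gamma_0$ is non degenerate.
\end{lemma}

\begin{proof}
By antipodal symmetry we may treat odd and even fields $Y$ separately.

On a single great circle and for odd $Y$, the function $Y^\top$ is $\pi$-periodic and $Y^\perp$ is $\pi$-antiperiodic. So the contribution of the circle to $Q$ is non negative and vanishes only for infinitesimal rotations. Hence an odd $Y\in\ker Q$ is an infinitesimal rotation on each circle. The connectors then give
\[
Y(b)\cdot b'+b\cdot Y(b')=0
\]
for the four chosen pairs, and by bilinearity on all of $C\times C'$. Pick three disjoint bases of $\R^{n+1}$ among the $x_\alpha$, and let $A_j$ be the linear map agreeing with $Y$ on the $j$-th basis. Then $Y(x)=-A_j^Tx$ on the $\alpha$-circles whenever $x_\alpha$ is not in the $j$-th basis. In particular $A_i=-A_j^T$ for $i\neq j$. So all $A_j$ equal one skew matrix $A$, and $Y(x)=Ax$ on all $\alpha$-circles. By linearity the same holds on the connectors.

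For even $Y$, the function $Y^\top$ is antiperiodic and $Y^\perp$ is periodic, so the form of a single circle has no kernel. Let $Y_1$ be the values at the feet and $Y_2$ those at the $\pm x_\alpha$. The even part of the Hessian reads $Q'(Y_1)+TQ''(Y_1,Y_2)$. The form $Q'$ is non degenerate, since the connectors are disjoint. The form $Q''(0,\cdot)$ is positive definite, since the feet cut each $\alpha$-circle into arcs shorter than $\pi$. Thus the determinant is a polynomial in $T$ which is non zero for small $T>0$, and hence for some $T\in[1,2]$.
\end{proof}

The net $\Gamma_0$ fails to be admissible only at the points $x=\pm x_\alpha$, where eight spokes meet. There we insert a \emph{web} of radius $\rho$ with $P$ layers. For $j=1,\dots,P$ join the eight points on the spokes at distance $\rho(1-\frac{j-1}{2P})$ from $x$ to a geodesic octagon, and delete the spokes inside the last one. Between the octagons $j$ and $j+1$ give the spokes the tension $2^{-j}T$. Let $\phi_j$ be the angle between a side of octagon $j$ and the inward direction. The vertices are balanced, if this octagon has tension
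\[
\frac{2^{-j}T}{2\cos\phi_j}\ \text{ for }j<P\qquad\text{and}\qquad\frac{2^{1-P}T}{2\cos\phi_P}\ \text{ for }j=P .
\]
As $\rho\to0$ we have $\phi_j\to67.5^\circ$ and $2\cos\phi_j\to0.76\dots$ uniformly in $j$. So the conditions on angles and ratios hold for small $\rho$.

\begin{proof}[Proof of Proposition \ref{dense}]
Let $\Gamma_r$ arise from $\Gamma_0$ by inserting at $x_\alpha$ a web with $\rho=rw_\alpha$ and $P=\lceil r^{-1/2}\rceil$, and at $-x_\alpha$ a web with $\rho=r$ and one layer. With respect to $\sum\theta_e^{-1}\mathcal H^1\lfloor e$, the web at $x_\alpha$ has mass $(w_\alpha+o(1))M_r$. Here $M_r\gtrsim r2^{P/(s-1)}\to\infty$ does not depend on $\alpha$. The rest of $\Gamma_r$ has bounded mass, so $\mu_{\Gamma_r}\rightharpoonup\sum w_\alpha\delta_{x_\alpha}$ as $r\to0$.

Suppose that $\Gamma_r$ is degenerate along a sequence $r\to0$. Then its form $Q_r$ has a kernel element $Y_r$, whose values at the feet are orthogonal to those of all infinitesimal rotations, with
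\[
\sum_eT_e\int_e|Y_r'|^2+|Y_r|^2=1 .
\]
Outside the webs $Y_r$ is bounded in $W^{1,2}$, and its oscillation on each outermost octagon is $O(\sqrt r)$. So along a subsequence $Y_r$ converges outside the webs, uniformly and weakly, to a continuous field $Y$ on $\Gamma_0$.

Test $Y_r$ with a field which near each $\pm x_\alpha$ is the restriction of a smooth vector field on $S^n$. The webs contribute $O(\sqrt r)$, since $\sum T_e\ell_e=O(r)$ over their edges. Such test fields are dense on $\Gamma_0$, so $Y\in\ker Q$. Lemma \ref{frame} and the orthogonality give $Y=0$.

A point on an edge $e$ of a web is joined to the outside by a path of length $O(r)$, along which the tension is at least $T_e/2$. Hence $T_e|Y_r|^2$ is uniformly bounded. The webs have total length $O(rP)\to0$, and we conclude $\sum_eT_e\int_e|Y_r|^2\to0$ over all of $\Gamma_r$. This contradicts
\[
0=Q_r(Y_r)\geq1-3\sum_eT_e\int_e|Y_r|^2 . \qedhere
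\]
\end{proof}

\section{Preliminaries}\label{s3}

The conformal orbit of the solution $1$ of $Lu=f(u)$ consists of the bubbles
\[
\varphi_{a,\lambda}(x)=\Big(\frac{\lambda}{1+\frac14(\lambda^2-1)|x-a|^2}\Big)^{s/2},\qquad a\in S^n,\ \lambda\geq1 .
\]
It is equivariantly parametrised by hyperbolic space $\mathbb H^{n+1}$, with polar coordinates $(a,\log\lambda)$ around the origin $o$. For $z=(z_0,\dots,z_m)\in(\mathbb H^{n+1})^{m+1}$ let $\varphi_i$ be the bubble of $z_i$, and $N_i$ the tangent space of the orbit at $\varphi_i$. Put
\[
U=\varphi_0-\sum_{i=1}^m\varphi_i,\qquad N=N_0+\dots+N_m .
\]
Given $C_0$ and small $h>0$, we consider the configurations with $z_0=o$ and $z_i=(a_i,\lambda_i)$ satisfying
\begin{equation}\label{H}
m<\frac{C_0}h,\quad\frac1{C_0}<h^2\lambda_i<C_0,\quad|a_i-a_j|>\frac{2h}{C_0},\quad\max_x\sum_j\Big(1+\frac{|x-a_j|}h\Big)^{-2}<C_0 .
\end{equation}
Their images under $G$ form an open set $\mathcal Z_h$. For $z_0=o$ define
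\begin{equation}\label{E}
q_i=\Big(\frac4{\lambda_i}\Big)^{s/2},\qquad\varepsilon_{ij}=\frac{q_iq_j}{|a_i-a_j|^s},\qquad E=\sum_iq_i-\sum_{i<j}\varepsilon_{ij}.
\end{equation}
In this section implicit constants depend on $n$ and $C_0$ only. By invariance all estimates may be made for $z_0=o$.

Let $r_i=|x-a_i|$ and $\chi=h/\min_ir_i$. The balls $B_i=\{r_i<h/C_0\}$ are disjoint, and we call their union $B$. Since $\varphi_i\simeq(h/(h^2+r_i))^s$, the last condition in \eqref{H} gives
\begin{equation}\label{sums}
\sum_{j\geq1:\ x\notin B_j}\varphi_j^{\gamma/s}\lesssim\min(1,\chi^{\gamma-2})\quad\text{for }\gamma\geq2 .
\end{equation}
Moreover, for $0\leq\gamma'<n<\gamma$,
\begin{equation}\label{ints}
\int_{B_i}\chi^{\gamma'}+\int_{B_i^c}\Big(\frac h{r_i}\Big)^\gamma(1+\chi^{\gamma'})\lesssim h^n,\qquad\int_B\chi^{\gamma'}+\int_{B^c}\chi^\gamma\lesssim h^{n-1}.
\end{equation}
Let $\sigma_{ij}$ be the hyperbolic cosine of the distance between $z_i$ and $z_j$. Then
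\begin{equation}\label{sigma}
\sigma_{0i}=\frac{\lambda_i+\lambda_i^{-1}}2,\qquad\sigma_{ij}=\frac12\Big(\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}\Big)+\frac18(\lambda_i-\lambda_i^{-1})(\lambda_j-\lambda_j^{-1})|a_i-a_j|^2,
\end{equation}
and all these are $\gtrsim h^{-2}$ for distinct indices.

\begin{lemma}\label{inv}
For small $h$ and $z\in\mathcal Z_h$ the operator $\nabla^2J_1(U)$ is uniformly bounded, and its compression to $N^\perp$ has a uniformly bounded inverse. Moreover $\|\sum\zeta_i\|^2=(1+O(h))\sum\|\zeta_i\|^2$ for $\zeta_i\in N_i$.
\end{lemma}

\begin{proof}
Define $S_i:W^{1,2}\to L^2$ by $S_iv=\sqrt p\,\varphi_i^{2/s}v$, and let $S=(S_0,\dots,S_m)$. As $f'$ is even and $(p-1)$-H\"older, \eqref{sums} gives $|f'(U)-\sum_{i\geq0}f'(\varphi_i)|\lesssim\min(1,\chi^2)$. This tends to zero in $L^{n/2}$, so $\nabla^2J_1(U)=1-S^*S+o(1)$.

By conformal invariance $\|S_iS_j^*\|$ depends only on $\sigma_{ij}$. For $\lambda\geq2$ we have $\varphi_{a,\lambda}^{2/s}\lesssim\lambda^{-1}|x-a|^{-2}$. So by the Hardy--Rellich inequality $\varphi_{a,\lambda}^{2/s}L^{-1}$ has norm $\lesssim\lambda^{-1}$ on $L^2$. Hence $\|S_iS_j^*\|\lesssim\sigma_{ij}^{-1}\lesssim h^2$ for $i\neq j$, and
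\[
SS^*=\mathcal D+O(h),\qquad\mathcal D=\operatorname{diag}(S_iS_i^*).
\]
Each block of $\mathcal D$ is unitarily equivalent to $pL^{-1}$, whose eigenspace for the isolated eigenvalue $1$ is the space $N_0$ of linear functions. Thus $\|S\|\lesssim1$, $S_i^*S_i=1$ on $N_i$, and $\ker(1-\mathcal D)=\bigoplus S_iN_i$.

Writing $\zeta=\sum\zeta_i=S^*(S_i\zeta_i)_i$, we obtain the norm identity and $\|(1-S^*S)\zeta\|\lesssim h\|\zeta\|$. If $v\perp N$, then $Sv\perp\ker(1-\mathcal D)$. Therefore
\[
\|Sv\|\lesssim\|(1-SS^*)Sv\|\lesssim\|(1-S^*S)v\|,
\]
and so $\|v\|\lesssim\|(1-S^*S)v\|$. The component of $(1-S^*S)v$ in $N$ is $O(h)\|v\|$ by symmetry. The compression is self-adjoint and bounded below, and the claim follows.
\end{proof}

Below $\partial$ stands for $\lambda_i\partial_{\lambda_i}$ or for a component of $h\nabla_{a_i}$, and $c_0=\int|x-a|^{-s}dx$.

\begin{lemma}\label{inter}
For $z_0=o$ and $w_i=U+\varphi_i$ there holds $\langle\partial\varphi_i,w_i\rangle=c_0\,\partial E+O(h^n)$.
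\end{lemma}

\begin{proof}
Moving $z_j$ to $o$ shows
\[
\langle\varphi_i,\varphi_j\rangle=\sigma_{ij}^{-s/2}\,I\Big(\sqrt{1-\sigma_{ij}^{-2}}\Big),\qquad I(r)=\int(1-rx_1)^{-s/2}dx .
\]
Here $I(1)=2^{s/2}c_0$ and $I'(r)=O(|\log(1-r)|)$ near $r=1$. With \eqref{sigma} we find $\partial\langle\varphi_i,1\rangle=c_0\partial q_i+O(h^2q_i)$ and $\partial\langle\varphi_i,\varphi_j\rangle=c_0\partial\varepsilon_{ij}+O(h^2\varepsilon_{ij})$. Finally $q_i+\sum_j\varepsilon_{ij}\lesssim h^s$.
\end{proof}

\begin{proposition}\label{red}
Let $h$ be small, $z\in\mathcal Z_h$ and $\|K-1\|_\infty<h^{2n}$. There is a unique small $v\in N^\perp$ such that $u=U+v$ satisfies $\nabla J_K(u)\in N$. It is of class $C^1$ in $(z,K)$, and $\Psi_K(z)=J_K(u)$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Psi_K(gz)=\Psi_{K\circ g}(z)$ for $g\in G$, and the derivative of $\Psi_K(z)$ in a direction $\dot K$ is $-\frac1{2^*}\int\dot K|u|^{2^*}$.
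\item If $z$ is a critical point of $\Psi_K$, then $u$ is a sign changing solution of \eqref{eq}.
\item For $z_0=o$ we have $\partial\Psi_K=c_0\,\partial E+O(h^{s+5/4})$.
\item For $z_0=o$ and $m\simeq h^{-1}$ we have $\int|u|^{2^*}\simeq h^{-1}$ and $\mu_u-\frac1m\sum_i\delta_{a_i}\rightharpoonup0$, uniformly as $h\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\beta=\frac{2n}{n+2}$, so that $5\beta<n<(s-2)\beta$. By \eqref{sums} the error $\mathcal R=LU-f(U)$ satisfies
\begin{equation}\label{R}
\mathcal R=-f'(\varphi_i)w_i+O(1)\ \text{ and }\ |w_i|\lesssim1\ \text{ on }B_i,\qquad|\mathcal R|\lesssim\chi^{s-2}\ \text{ on }B^c .
\end{equation}
Since $f'(\varphi_i)\lesssim\chi^4$, we get from \eqref{ints}
\[
\|\mathcal R\|_{L^\beta}\lesssim\varrho:=h^{\frac{n-1}\beta}=h^{\frac{n+1}2-\frac1n}.
\]
Also $\|\nabla^2J_1(U+v)-\nabla^2J_1(U)\|\lesssim\|v\|^{p-1}$. As $\int|U|^{2^*}\lesssim h^{-1}$, the first two derivatives of $J_K-J_1$ are $O(h^{2n-1})$ near $U$, which is negligible in all that follows. Lemma \ref{inv}, the contraction principle and the implicit function theorem now give $v$, with
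\[
\|v\|+\|\zeta\|\lesssim\varrho,\qquad\text{where }\zeta=\nabla J_K(u)=\sum\zeta_i,\quad\zeta_i\in N_i .
\]
Statement (i) follows from uniqueness and from $\partial_Kv\in N^\perp$.

Let a dot denote the derivative along a unit vector at $z_i$. Differentiating $v\perp N_j$ gives $\langle\zeta_j,\dot v\rangle=0$ for $j\neq i$ and, by homogeneity of the orbit, $|\langle\zeta_i,\dot v\rangle|\lesssim\|\zeta_i\|\|v\|$. Hence
\begin{equation}\label{dot}
\dot\Psi_K=\langle\zeta,\dot U\rangle+O(\varrho\|\zeta_i\|).
\end{equation}
At a critical point this yields $\|\zeta\|^2=\sum\langle\zeta,\zeta_i\rangle\lesssim\varrho\|\zeta\|^2$, so $\zeta=0$. Both $U^+$ and $U^-$ have $L^{2^*}$ norm bounded away from zero, so $u$ changes sign. This is (ii).

For (iii) let $Y=\partial\varphi_i$ and note that $s+\frac54=n-\frac34$. The vector $\partial$ has hyperbolic length $\lesssim h^{-1}$, so \eqref{dot} gives $\partial\Psi_K=-\langle\zeta,Y\rangle+O(h^{-1}\varrho^2)$, where $h^{-1}\varrho^2=h^{n-2/n}$. We have
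\[
|Y|\lesssim\varphi_i\Big(1+\frac h{h^2+r_i}\Big),\qquad LY=f'(\varphi_i)Y,\qquad\langle v,Y\rangle=0 .
\]
Thus, up to the negligible term from $K-1$,
\[
-\langle\zeta,Y\rangle=-\int\mathcal RY+\int\big(f(U+v)-f(U)-f'(\varphi_i)v\big)Y .
\]
On $B_i^c$ we have $|w_i|\lesssim1+\chi^s$ and $|Y|\lesssim\varphi_i$. So \eqref{R} and \eqref{ints} give
\[
\Big|\int\mathcal RY+\langle Y,w_i\rangle\Big|\lesssim\int_{B_i}\chi^{s+1}+\|\mathcal R\|_{L^\beta}\|\varphi_i\|_{L^{2^*}(B_i^c)}+\int_{B_i^c}\varphi_i^p|w_i|\lesssim h^n+\varrho h^{\frac s2}\lesssim h^{n-\frac34}.
\]
Since $1<p<2$, there holds $|f'(-\varphi_i+w)-f'(\varphi_i)|\lesssim\min(\varphi_i^{p-2}|w|,|w|^{p-1})$, and the right side is subadditive in $w$. Hence the remaining integral is at most a multiple of
\[
h^{-1}\int\varphi_i^{p-1}v^2+\Big(\|\chi^5\|_{L^\beta(B_i)}+\|\varphi_i(1+\chi^4)\|_{L^\beta(B_i^c)}\Big)\|v\|\lesssim h^{-1}\varrho^2+h^{\frac{n+2}2}\varrho\lesssim h^{n-\frac34}.
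\]
Lemma \ref{inter} now proves (iii).

Finally $u+\sum_i\mathbf 1_{B_i}\varphi_i$ is bounded in $L^{2^*}$ by \eqref{sums}, while $\int_{B_i}\varphi_i^{2^*}=|S^n|+o(1)$ for every $i$. This gives (iv).
\end{proof}

\section{Chain construction}\label{s4}

Fix an admissible net $\Gamma$. In this section $C$ and $O(\cdot)$ refer to \emph{absolute} constants, while $\lesssim$ and $o(1)$, as $h\to0$, may depend on $n$ and $\Gamma$. We put
\[
\eta=\frac1s+s\sum_{l\geq2}l\,(0.52\,l)^{-s}.
\]
Then $\eta\to0$ as $n\to\infty$. The number $n_0$ is fixed by requiring $\eta$ to be smaller than an absolute constant for all $n\geq n_0$. In particular it does not depend on $\Gamma$.

Divide each edge $e$ into $\lceil\ell_e/(h\theta_e)\rceil$ equal arcs. The division points $a_i^0$, including the vertices, are called \emph{nodes}. Their number is $m\simeq h^{-1}$, and
\begin{equation}\label{emp}
\frac1m\sum_i\delta_{a_i^0}\rightharpoonup\mu_\Gamma .
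\end{equation}
Consecutive nodes form a \emph{link} $i\sim j$, and $l_{ij}$ denotes the distance of two nodes counted in links.

Choose a small submanifold $\Sigma\ni y^0$ of vertex positions, which is everywhere complementary to the rotation orbits, and on which $y^0$ is the only critical point of $\mathcal E$. This critical point is non degenerate. For small $\delta>0$ let $D_h$ be the set of all $(a_i,q_i)_i\in(S^n\times\R_+)^m$ with vertices in $\Sigma$, such that for all nodes $i$ and all links $i\sim j$ on an edge $e$
\begin{equation}\label{D}
\begin{gathered}
|a_i-a_i^0|<\delta,\qquad\Big|\frac{a_j-a_i}{|a_j-a_i|}-\frac{a_j^0-a_i^0}{|a_j^0-a_i^0|}\Big|<10^{-3},\\
\frac12<\frac{4\varepsilon_{ij}}{(h\theta_e)^s}<2,\qquad\frac12<\frac1{q_i}\sum_{j'\sim i}\varepsilon_{ij'}<2 .
\end{gathered}
\end{equation}
Closures, boundaries, critical points and degrees refer to the manifold of configurations with vertices in $\Sigma$.

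\begin{proposition}\label{degree}
Let $n\geq n_0$, let $\delta$ be small depending on $n$ and $\Gamma$, and let $A>0$. Then for small $h$
\begin{enumerate}[label=(\roman*)]
\item $\overline D_h$ is compact and satisfies \eqref{H} with some $C_0$ independent of $h$;
\item if $|q_i\partial_{q_i}R|+h|\nabla_{a_i}R|\leq Ah^{s+5/4}$ for all $i$, then $E+R$ has no critical point on $\partial D_h$;
\item $\deg(\nabla E,D_h,0)=\pm1$.
\end{enumerate}
\end{proposition}

We begin with the geometry of configurations in $\overline D_h$. For adjacent edges the ratio of the numbers $\theta_e^s$ is at most $4$. Hence the second line of \eqref{D} and $|a_i-a_j|^s=q_iq_j/\varepsilon_{ij}$ give, for nodes and links on $e$,
\begin{equation}\label{size}
\frac1C\leq\frac{q_i}{(h\theta_e)^s}\leq C,\qquad\frac1C\leq\frac{|a_i-a_j|^s}{(h\theta_e)^s}\leq C,\qquad|a_i-a_j|=h\theta_e\big(1+O(1/s)\big).
\end{equation}
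Call two nodes \emph{near}, if $l_{ij}\leq r_0/h$, and \emph{far} otherwise. We take $r_0$ so small that near nodes are joined by a unique shortest path, which meets at most one vertex, and along which the tangent of each edge turns by less than $10^{-3}$. By the angle condition there is then a unit vector, whose scalar product with the direction of every link of this path is at least $\sin32.5^\circ-2\cdot10^{-3}>0.53$. So for near nodes, and any edge $e$ met by their path,
\begin{equation}\label{near}
|a_i-a_j|\geq0.52\,l_{ij}h\theta_e,\qquad\varepsilon_{ij}\leq C(h\theta_e)^s(0.52\,l_{ij})^{-s}.
\end{equation}
For far nodes $|a_i-a_j|\gtrsim1$, provided $\delta$ is small. In particular a ball of radius $r\geq h$ contains $\lesssim r/h$ of the $a_i$. This proves (i).

For $t\in[0,1]$ let $t_{ij}=1$ on links and $t_{ij}=t$ otherwise. We deform $E=E_1$ through
\[
E_t=\sum_iq_i-\sum_{i<j}t_{ij}\varepsilon_{ij}.
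\]
In terms of the bivectors $\omega_{ij}=\varepsilon_{ij}|a_i-a_j|^{-2}a_i\wedge a_j=-\omega_{ji}$ we have
\begin{equation}\label{grad}
q_i\partial_{q_i}E_t=q_i-\sum_jt_{ij}\varepsilon_{ij},\qquad a_i\wedge\nabla_{a_i}E_t=-s\sum_jt_{ij}\omega_{ij}.
\end{equation}
The following Liouville type result describes equilibria far from the vertices.

\begin{lemma}\label{liou}
Let $b_j\in\R^{n+1}$ and $q_j>0$ for $j\in\Z$, and put $d_j=b_{j+1}-b_j$ and $\varepsilon_{ij}=q_iq_j|b_i-b_j|^{-s}$. Suppose that $q_j$ and $|d_j|^s$ lie in $[1/C,C]$, that all $d_j/|d_j|$ are within $10^{-3}$ of one unit vector, and that for all $j$
\[
\sum_{i\neq j}t_{ij}\varepsilon_{ij}=q_j,\qquad\sum_{i\leq j<i'}t_{ii'}\varepsilon_{ii'}\frac{b_{i'}-b_i}{|b_{i'}-b_i|^2}=F .
\]
If $n\geq n_0$, then $d_j=d$ is constant and
\[
F=\kappa_t|d|^{s-2}d,\qquad\text{where }\ \frac1{4\kappa_t}=1+t\sum_{l\geq2}l^{-s}.
\]
\end{lemma}

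\begin{proof}
Denote by $[\,\cdot\,]$ the supremum over $j$ of the change of a quantity under $j\mapsto j+1$, and let
\[
M=[\log q_j]+[\log|d_j|]+\big[d_j/|d_j|\big]<\infty .
\]
Shifting both indices by one changes $b_{i+l}-b_i$ by at most $ClM$. So it changes a term of range $l\geq2$ in either sum by at most $Cs(0.52\,l)^{-s}M$.

Write $\varepsilon_j=\varepsilon_{j,j+1}$. The second equation gives $[\varepsilon_jd_j/|d_j|^2]\leq C\eta M$, and therefore
\[
\big[d_j/|d_j|\big]\leq C\eta M,\qquad[\log\varepsilon_j]\leq[\log|d_j|]+C\eta M .
\]
The first equation, divided by $q_j$, gives $[\log q_j]\leq[\log\varepsilon_j]+C\eta M$. From $|d_j|^s=q_jq_{j+1}/\varepsilon_j$ we infer
\[
s[\log|d_j|]\leq3[\log|d_j|]+C\eta M .
\]
Thus $M\leq C\eta M$, and so $M=0$. The equations now read $q=2\kappa_t|d|^s$ and $4\kappa_tF=q^2|d|^{-s-2}d$.
\end{proof}

\begin{lemma}\label{apriori}
Let $h\to0$ and $t=t_h\in[0,1]$. Consider configurations in $\overline D_h$ with $\max_i|\partial_{q_i}E_t|\to0$ and
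\[
|\nabla_\Sigma E_t|+\sum_{i\text{ not a vertex}}|\nabla_{a_i}E_t|=o(h^{s-1}).
\]
Then they lie in $D_h$ for small $h$.
\end{lemma}

\begin{proof}
We may pass to subsequences, and in particular assume that $t$ converges. As $E_t$ is rotation invariant and $\Sigma$ is complementary to the rotations, the hypothesis implies $\sum_i|\nabla_{a_i}E_t|=o(h^{s-1})$ with the vertices included.

For an oriented link $(i,j)$ define the flux $\Omega_{ij}=\sum t_{i'j'}\omega_{i'j'}$. The sum runs over the ordered near pairs $(i',j')$ whose shortest path passes from $i$ to $j$. There are at most $Cl$ such pairs at distance $l$. Hence \eqref{size} and \eqref{near} give
\begin{equation}\label{flux}
|\Omega_{ij}-\omega_{ij}|\leq C\eta\,h^{s-1}T_e,\qquad\frac1C\leq\frac{|\omega_{ij}|}{h^{s-1}T_e}\leq C .
\end{equation}
In $\sum_{j\sim i}\Omega_{ij}$ a path with $i$ in its interior cancels against its reverse. So this sum equals $\sum_{j\text{ near }i}t_{ij}\omega_{ij}$. All far pairs together contribute $\lesssim h^{2s-2}$ to \eqref{grad}. Therefore
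\[
\sum_i\Big|\sum_{j\sim i}\Omega_{ij}\Big|=o(h^{s-1}).
\]
It follows that $h^{1-s}\Omega_{ij}$ converges, uniformly along each oriented edge $e$, to a bivector $\Omega_e\neq0$. At each vertex the outgoing $\Omega_e$ sum to zero.

Consider links $(i,j)$ on $e$, whose distance in links from the vertices tends to infinity, with $a_i\to x$. Centre at $a_i$, divide lengths by $h\theta_e$ and charges by $(h\theta_e)^s$. By \eqref{size}, \eqref{near} and dominated convergence we obtain in the limit a chain in $x^\perp$ as in Lemma \ref{liou}, with $T_e\,x\wedge F=\Omega_e$. Hence $(h\theta_e)^{-1}a_i\wedge a_j\to W_e$, where $W_e$ is determined by
\[
\Omega_e=\kappa_tT_e|W_e|^{s-2}W_e .
\]
Parametrise the polygon of the $a_i$ on $e$ by the arc length of the corresponding $a_i^0$. These polygons converge uniformly to a Lipschitz curve $\gamma_e$ in $S^n$ with $\gamma_e\wedge\gamma_e'=W_e$. So $\gamma_e$ is a geodesic of constant speed. It is minimising, being $\delta$-close to $e$. Thus $|W_e|=\ell_e(y)/\ell_e$, where $y\in\Sigma$ is the limit of the vertices.

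The relations $\sum\Omega_e=0$ now say that $y$ is critical for $\mathcal E$. Hence $y=y^0$, and $\gamma_e$ is the unit speed parametrisation of $e$. In particular $\max|a_i-a_i^0|\to0$. For \emph{every} link on $e$, including those next to a vertex, \eqref{flux} becomes
\[
\frac{4\varepsilon_{ij}}{|a_j-a_i|^2}(a_j-a_i)=(h\theta_e)^{s-1}\Big(\frac{a_j^0-a_i^0}{|a_j^0-a_i^0|}+O(\eta)+o(1)\Big).
\]
Together with \eqref{size} this makes the second and third conditions in \eqref{D} strict. Finally \eqref{grad} and \eqref{near} give $q_i^{-1}\sum_{j\sim i}\varepsilon_{ij}=1+O(\eta)+o(1)$, so the fourth is strict as well.
\end{proof}

\begin{lemma}\label{nn}
For small $h$ the function $E_0$ has exactly one critical point in $D_h$, and it is non degenerate.
\end{lemma}

\begin{proof}
By \eqref{grad} the equations for the positions of the interior nodes say that $\omega_{ij}$ is constant along each edge $e$. Equivalently these nodes lie in order on the arc between the end points, and $\tau_e=4h^{1-s}|\omega_{ij}|$ does not depend on the link. On $D_h$ the vector $\tau=(\tau_e)$ lies in the box $\frac14\leq\tau_e/T_e\leq4$. Including the equations for the $q_i$, the link lengths $d_{ij}$ have to solve
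\[
\varepsilon_{ij}=\frac{h^{s-1}\tau_e\,d_{ij}}{4\sqrt{1-d_{ij}^2/4}},\qquad q_i=\sum_{j\sim i}\varepsilon_{ij},\qquad\log d_{ij}=\frac1s\log\frac{q_iq_j}{\varepsilon_{ij}} .
\]
For $\tau$ in the box this is a fixed point problem for the numbers $\log(d_{ij}/h\theta_e)$. It maps the unit ball of the maximum norm into a ball of radius $O(1/s)$, with Lipschitz constant at most $4/s$. So it has a unique solution, with bounded derivatives in $\tau$.

Each equation involves adjacent links only. Hence, as the distance in links from the vertices grows, the solution and its $\tau$-derivative approach those of the constant solution $d=h\tau_e^{1/(s-1)}(1+o(1))$, uniformly in $h$. The total lengths therefore satisfy
\[
\Lambda_e^h(\tau):=\sum_{i\sim j\text{ on }e}2\arcsin\frac{d_{ij}}2\longrightarrow\ell_e\Big(\frac{\tau_e}{T_e}\Big)^{\frac1{s-1}}\quad\text{in }C^1 .
\]
What remains is a system for $\tau$ and $y\in\Sigma$, whose size does not depend on $h$:
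\begin{equation}\label{fin}
\Lambda^h_e(\tau)=\ell_e(y)\ \text{ for all }e,\qquad\sum_e\tau_e\nabla_\Sigma\ell_e(y)=0 .
\end{equation}
Its limit is equivalent to $\tau_e=T_e(\ell_e(y)/\ell_e)^{s-1}$ and $\nabla_\Sigma\mathcal E(y)=0$. This has the single solution $((T_e),y^0)$, which is regular. So for small $h$ also \eqref{fin} has a single solution with $\max|y_v-y_v^0|\leq\delta$, it is regular, and it converges to $((T_e),y^0)$. The corresponding configuration satisfies \eqref{D}.

Consider a kernel element of the Hessian. The variation of $\omega_{ij}$ is constant along each edge, so to first order the nodes stay on the great circle through the end points. The variations of $d_{ij}$ and $q_i$ solve the linearised fixed point problem, so they are those induced by the variation $\dot\tau$. Thus $(\dot\tau,\dot y)$ solves the linearisation of \eqref{fin} and vanishes. Then the whole kernel element vanishes.
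\end{proof}

\begin{proof}[Proof of Proposition \ref{degree}]
Part (i) was shown above. At a critical point of $E+R$ the two quantities in Lemma \ref{apriori} are $\lesssim Ah^{5/4}$ and $\lesssim Amh^{s+1/4}=o(h^{s-1})$. This gives (ii). By the same lemma no $E_t$ has a critical point on $\partial D_h$. So (iii) follows from homotopy invariance and Lemma \ref{nn}.
\end{proof}

\section{Balanced solutions}

Let $k$ satisfy \eqref{kw}. Let $\mathfrak h=\{X\in\mathfrak g:Xk\equiv0\}$ and let $\mathfrak m$ be a linear complement of $\mathfrak h$ in $\mathfrak g$. Denote by $e^X$ the time one flow of $X$, and for a measure $\mu$ define
\[
\Phi_\mu:\mathfrak m\to\R,\qquad\Phi_\mu(X)=\int k\circ e^X\,d\mu .
\]
Then \eqref{bal} says that $0$ is a critical point of $\Phi_\mu$. The next lemma is the reason why no non degeneracy of $k$ is needed.

\begin{lemma}\label{ndm}
There are probability measures satisfying \eqref{bal}. Those for which $\nabla^2\Phi_\mu(0)$ is non degenerate are weakly dense among them.
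\end{lemma}

\begin{proof}
The first statement is well known, cf.\ \cite[Section 6]{GLM}. By \eqref{kw} the function $\psi\mapsto\int e^\psi$ is coercive on the finite dimensional space $\{Xk:X\in\mathfrak g\}$. At its minimiser the normalised measure $\mu_*=e^\psi dx/\int e^\psi$ satisfies \eqref{bal}.

Consider the signed measure $\nu=-\operatorname{div}(|\nabla k|^{n-2}\nabla k)\,dx$. It has a continuous density and total mass zero. By conformal invariance $\int|\nabla(k\circ e^{tX})|^n$ does not depend on $t$. Differentiating once and twice at $t=0$ gives $\int Xk\,d\nu=0$ and
\[
\nabla^2\Phi_\nu(0)(X,X)=\int X^2k\,d\nu\leq-\int|\nabla k|^{n-2}|\nabla Xk|^2 .
\]
If the last integral vanishes, then $\nabla Xk=0$ wherever $Xk\neq0$. So $Xk$ is constant, and the constant is zero as $k$ has a critical point. Thus $\nabla^2\Phi_\nu(0)$ is negative definite on $\mathfrak m$.

Now let $\mu$ satisfy \eqref{bal} and let $\sigma>0$ be small. For small $t>0$ the measure $(1-\sigma)\mu+\sigma\mu_*+t\nu$ is a probability measure satisfying \eqref{bal}. The determinant of its Hessian is a polynomial in $t$ with non zero leading coefficient. So it does not vanish for small $t>0$.
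\end{proof}

\begin{proposition}\label{main}
Let $n\geq n_0$, let $k$ satisfy \eqref{kw}, and let $\mathcal U$ be a weak neighbourhood of a probability measure $\mu$ satisfying \eqref{bal}. Then for all small $h$ and all $c>h^{-2n}\|k\|_\infty$, equation \eqref{eq} with $K=1+k/c$ has a sign changing solution with $\mu_u\in\mathcal U$ and $\int|u|^{2^*}\simeq h^{-1}$.
\end{proposition}

\begin{proof}
By Lemma \ref{ndm} we may assume that $\nabla^2\Phi_\mu(0)$ is non degenerate. Choose a small ball $\mathcal B\subset\mathfrak m$ around $0$, whose closure contains no other critical point of $\Phi_\mu$, so that $\deg(\nabla\Phi_\mu,\mathcal B,0)=\pm1$. If $\mathcal B$ is small enough, there is a convex weak neighbourhood $\mathcal V$ of $\mu$ such that for all $\mu'\in\mathcal V$
\[
\nabla\Phi_{\mu'}\neq0\ \text{ on }\partial\mathcal B\qquad\text{and}\qquad(e^X)_*\mu'\in\mathcal U\ \text{ for }X\in\mathcal B .
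\]
For constant $k$ we have $\mathfrak m=0$, and this factor is omitted below.

By Proposition \ref{dense} choose an admissible net with $\mu_\Gamma$ in the interior of $\mathcal V$. For $(\xi,X)\in\overline D_h\times\overline{\mathcal B}$ let $u_{\xi,X}$ be the function which Proposition \ref{red} assigns to $z=(o,\xi)$ and $K\circ e^X$. We take first $\delta$ and then $h$ small. Then \eqref{emp}, \eqref{D} and Proposition \ref{red}(iv) show that $\mu_{\xi,X}:=\mu_{u_{\xi,X}}$ always lies in $\mathcal V$. Consider
\[
\mathcal F(\xi,X)=\Psi_K\big(e^X(o,\xi)\big)=\Psi_{K\circ e^X}(o,\xi).
\]
By Proposition \ref{red}(i), the gradient $\nabla_X\mathcal F$ is a negative multiple of $\nabla\Phi_{\mu'}(X)$ with $\mu'=\mu_{\xi,X}$. So the critical points of $\mathcal F$ are the zeros at $t=1$ of the continuous homotopy
\[
\Big((1-t)c_0\nabla E(\xi)+t\nabla_\xi\mathcal F(\xi,X),\ \ \nabla\Phi_{\mu'}(X)\big|_{\mu'=(1-t)\mu+t\mu_{\xi,X}}\Big).
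\]
The first component does not vanish for $\xi\in\partial D_h$, by Propositions \ref{red}(iii) and \ref{degree}(ii). The second does not vanish for $X\in\partial\mathcal B$. At $t=0$ we have a product map of degree $\pm1$, by Proposition \ref{degree}(iii). Hence $\mathcal F$ has a critical point $(\xi,X)$.

For $X'\in\mathfrak h$ we have $K\circ e^{X'}=K$, and the products $e^{X'}e^X$ give coordinates on $G$ near the identity. So $(e^X,\xi)$ is a critical point of $(g,\xi)\mapsto\Psi_K(g(o,\xi))$. The map $(g,\xi)\mapsto g(o,\xi)$ is a submersion into $(\mathbb H^{n+1})^{m+1}$. Indeed $G$ is transitive on the first factor, the stabiliser of $o$ is the orthogonal group, and $\Sigma$ is complementary to its orbits. Thus $e^X(o,\xi)$ is a critical point of $\Psi_K$. By Proposition \ref{red}(ii) and (iv), $u=(e^X)_*u_{\xi,X}$ is the required solution.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
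If $u$ solves \eqref{eq} for $1+k/c$, then $c^{-s/4}u$ solves it for $k+c$ and has the same measure $\mu_u$.

Assume (i) of Theorem \ref{t1}. By Lemma \ref{ndm} we may apply Proposition \ref{main} with any finite number of values $h_1\gg h_2\gg\dots$. For large $c$ this gives as many sign changing solutions with different values of the conformal invariant $\int|u|^{2^*}$. So (i) implies (iii), and (iii) trivially implies (ii). Finally (ii) implies (i) by \eqref{kwid}, since $\mu_u$ has full support.

In Theorem \ref{t2} the necessity of \eqref{bal} follows from \eqref{kwid}. Sufficiency follows from Proposition \ref{main}, applied to a decreasing basis of neighbourhoods of $\mu$. The last statement is the case $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $X_0=\nabla x_{n+1}\in\mathfrak g$ and $\psi=X_0x_{n+1}=1-x_{n+1}^2$. By compactness of the unit sphere of $\mathfrak g$, there are finitely many distinct points $b_j$, different from the poles, and non zero covectors $\xi_j$ at $b_j$, such that every non zero $Y\in\mathfrak g$ has $\xi_j(Y)<0$ for some $j$. Choose a diffeomorphism $\phi$, which is the identity outside a compact set $A$ avoiding the poles, such that $k=x_{n+1}\circ\phi$ satisfies $dk(b_j)=\xi_j$. Then $K=e^{\Lambda k}$ satisfies \eqref{kw} for all $\Lambda>0$.

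The field $X=\phi^*X_0$ equals $X_0$ outside $A$, and $Xk=\psi\circ\phi\simeq\psi$. After an integration by parts, $B_X=B_{X-X_0}$ is a quadratic form in $(u,\nabla u)$ with coefficients supported in $A$. So \eqref{poh} gives, for any solution and with constants independent of $\Lambda$,
\[
\Lambda\int\psi K|u|^{2^*}\lesssim\int_A|\nabla u|^2+u^2 .
\]
On the cylinder $\R\times S^{n-1}$ with $x_{n+1}=\tanh t$, the function $w=(\cosh t)^{-s/2}u$ decays exponentially together with its gradient and solves
\[
-\Delta w+\frac{s^2}4w=\frac{ns}4Kf(w).
\]
There $\psi=\cosh^{-2}t$ satisfies $\psi''\leq4\psi$. Testing with $\psi w$ yields
\[
\int_{\R\times S^{n-1}}\psi\Big(|\nabla w|^2+\Big(\frac{s^2}4-2\Big)w^2\Big)\leq\frac{ns}4\int_{S^n}\psi K|u|^{2^*}.
\]
For $n\geq5$ the left side controls $\int_A|\nabla u|^2+u^2$. Hence $\Lambda\lesssim1$, and there is no solution for large $\Lambda$.
\end{proof}

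We close by locating the use of high dimensions. Sections \ref{s2} and \ref{s3} hold for $n\geq11$, and Lemma \ref{ndm} needs no largeness of $n$. The constant $n_0$ enters only in Section \ref{s4}, where interactions between bubbles which are not neighbours must be small compared with those along links. To reach lower dimensions by this method one would have to construct the junctions without this smallness.

\end{document}
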